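# The Eyring–Kramers law without detailed balance: fast-switching, diffusion and jump processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp asymptotics of the time needed to escape from a stable equilibrium through a saddle. The result covers fully coupled piecewise deterministic Markov processes with fast switching, Freidlin–Wentzell diffusions and density-dependent jump processes, in any dimension. We assume no reversibility, no knowledge of the invariant measure and no regularity of the quasipotential. The noise may be degenerate, and the optimal escape paths may be degenerate or non-isolated. The rate is an explicit Laplace integral over a cross-section of these paths. As a special case we prove the formula predicted by Bouchet and Reygner.

## 1. Introduction

Faggionato, Gabrielli and Ribezzi Crivellari [FGR] study a point moving by $\dot x=F_\sigma(x)$ while the discrete state $\sigma$ jumps at fast, $x$-dependent rates. They prove averaging and large deviation principles, and show that the averaged dynamics of a molecular motor can be bistable. The natural next question is how long such a system takes to pass from one stable state to the other. Large deviation theory gives only the logarithm of this time [FW, Ki]. An asymptotic equivalent of the time itself is called an Eyring–Kramers law.

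**Previous results.** For reversible diffusions the law was proved in [BEGK, HKN]. It has been extended to non-reversible processes with an explicit Gibbs invariant measure: elliptic diffusions [LMS, LS], degenerate diffusions [BLM, LRS], and some piecewise deterministic samplers [LMN1].

Much less is known without a Gibbs measure.

- Sheu [Sh] and Mikami [Mi] found the asymptotics of the invariant density of an elliptic diffusion with one well.
- Berglund [Be] treated slowly and periodically forced one-dimensional diffusions.
- Le Peutrec, Michel and Nectoux [LMN2] found the sharp exit time of an elliptic diffusion with a globally smooth quasipotential and no saddle. They leave the saddle case open, noting the difficulty of describing the invariant measure there.

For escape through a saddle, the general formulas are, to my knowledge, only formal. They are due to Maier and Stein [MS2] and Bouchet and Reygner [BR] for diffusions, and to Keener and Newby [KN] for switching systems. The derivation in [BR] assumes that the quasipotential has a nondegenerate Hessian at the saddle. This excludes, for instance, the "grazing" escape paths of [MS2].

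**What is new.** Theorem 2 is an Eyring–Kramers law through saddles for all three classes of processes, with no structural assumption on the coefficients. Corollary 3 gives a complete asymptotic expansion in the nondegenerate case and proves the Bouchet–Reygner formula.

**Method.** We never describe the invariant measure near the saddle. We build an approximate invariant density from the well and an approximate committor from the saddle, and pair them in between. This is in the spirit of the tunnelling formula of Helffer and Sjöstrand [HS]. Their spectral arguments are not available here. Instead we solve a Poisson equation in the well, with errors small relative to an exponential weight, by superposing Gaussian beams [Ra]. Poisson equations were used for metastability in the reversible case in [RS].

## 2. Setting and results

### The process

Let $\Gamma$ be a finite set and $E$ a finite set of transitions. A transition $e$ goes from $e^-\in\Gamma$ to $e^+\in\Gamma$, with loops allowed. It has a rate $r_e(x)>0$ and a displacement $\nu_e\in\mathbb R^d$. We assume that the directed graph $(\Gamma,E)$ is strongly connected. The process $Z_t=(X_t,\sigma_t)$ has generator

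$$
Lf(x,\sigma)=F_\sigma\cdot\nabla f+\frac\varepsilon2\operatorname{tr}\big(\Sigma_\sigma\Sigma_\sigma^T\nabla^2f\big)+\frac1\varepsilon\sum_{e^-=\sigma}r_e(x)\big[f(x+\varepsilon\nu_e,e^+)-f(x,\sigma)\big].
$$

The coefficients $F_\sigma,\Sigma_\sigma,r_e$ are smooth functions of $x$. Only a bounded region matters, so we may assume that they and all their derivatives are bounded, and that $\inf r_e>0$.

The time-homogeneous model of [FGR] is the case $\Sigma=0$, $\nu=0$. Diffusions are the case $|\Gamma|=1$, $E=\emptyset$. Density-dependent jump processes are the case $|\Gamma|=1$, $F=0$, $\Sigma=0$.

Define a matrix acting on $z\in\mathbb R^\Gamma$ by

$$
(M(x,p)z)_\sigma=\Big(p\cdot F_\sigma+\tfrac12|\Sigma_\sigma^Tp|^2\Big)z_\sigma+\sum_{e^-=\sigma}r_e\big(e^{p\cdot\nu_e}z_{e^+}-z_\sigma\big).
$$

Let $H(x,p)$ be its Perron eigenvalue. Let $R$ and $\Lambda$ be the positive right and left eigenvectors, with $\sum_\sigma R_\sigma=|\Gamma|$ and $\Lambda\cdot R=1$. These objects are smooth, with $H(x,0)=0$ and $R(x,0)=\mathbf 1$. The averaged field and the effective diffusion matrix are

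$$
b(x)=H_p(x,0),\qquad D(x)=H_{pp}(x,0).
$$

The action of an absolutely continuous curve is

$$
I(\phi)=\int\mathcal L(\phi,\dot\phi)\,dt,\qquad \mathcal L(x,v)=\sup_p\,[p\cdot v-H(x,p)].
$$

Other curves have infinite action. The action vanishes exactly on orbits of $b$.

### Hypotheses

Let $\Omega\subset\mathbb R^d$ be bounded and open, and let $\tau$ be the exit time of $X$ from $\Omega$.

**(H1)** $\Omega$ contains a hyperbolic sink $a$ of $b$ and a finite nonempty set $S$ of hyperbolic saddles. Each $s\in S$ has a one-dimensional unstable manifold, with eigenvalue $\lambda_s>0$. One branch stays in $\Omega$ and tends to $a$. The other, called outgoing, leaves $\bar\Omega$. Every forward orbit that stays in $\bar\Omega$ converges to $a$ or to a point of $S$.

**(H2)** The ranges of $b'(a)^jD(a)$, $0\le j<d$, span $\mathbb R^d$. For each $s\in S$, the left eigenvector $n_s$ of $b'(s)$ for $\lambda_s$ satisfies $n_s^TD(s)n_s>0$. We normalize $n_s^TD(s)n_s=2\lambda_s$.

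A *path* is an absolutely continuous curve in $\bar\Omega$. At an infinite end of its time interval, its endpoint is understood as a limit. Define:

- $V(x)$, the infimum of the action of paths on $(-\infty,0]$ from $a$ to $x$;
- $W(x)$, the infimum for paths on $[0,\infty)$ from $x$ to $S$;
- $\Delta$, the infimum for paths on $\mathbb R$ from $a$ to $S$.

Thus $V+W\ge\Delta$.

**(H3)** $\Delta<\infty$, and $V(y)>\Delta$ for every $y\in\partial\Omega$ whose forward orbit stays in $\bar\Omega$.

For elliptic diffusions, (H2) and $\Delta<\infty$ are automatic. For the model of [FGR], the range of $D$ is spanned by the differences $F_\sigma-F_{\sigma'}$, so (H2) allows two-state switching in any dimension. In a bistable system, one takes for $\Omega$ a large ball minus a small closed ball around the second sink. Then (H3) says that the saddle is accessible and is cheaper to reach than the outer sphere.

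Let $\mathcal B$ be the open set of points whose forward orbit stays in $\Omega$ and tends to $a$. Let $\mathcal O$ be the compact set consisting of $S$ and the outgoing branches, each followed until it first leaves $\bar\Omega$. An *instanton* is a path from $a$ to $S$ with action $\Delta$, taken up to time translation. Let $\mathcal I$ be the union of the ranges of all instantons.

### Results

Hypotheses (H1)–(H3) are assumed throughout.

**Theorem 1.** *Instantons exist, $\mathcal I\subset\mathcal B\setminus\{a\}$, and $\mathcal I\cup\{a\}\cup S$ is compact. The function $V$ is smooth near $\mathcal I\cup\{a\}$, and $W$ is smooth near $\mathcal I\cup S$. There they satisfy $H(x,\nabla V)=0$ and $H(x,-\nabla W)=0$ respectively. The fields*

$$
v_-=H_p(x,\nabla V),\qquad v_+=H_p(x,-\nabla W)
$$

*have a common nonzero value $v$ on $\mathcal I$, and the instantons are the orbits of $v$.*

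For elliptic diffusions, smoothness of $V$ along minimizers goes back to Day and Darden [DD].

Given a smooth solution of $H(x,\nabla\psi)=0$, put

$$
\beta^\psi=\tfrac12\operatorname{tr}(H_{pp}\nabla^2\psi)+\sum_i\Lambda\cdot\big(M_{p_i}R_{x_i}-H_{x_i}R_{p_i}\big),\tag{1}
$$

evaluated at $p=\nabla\psi(x)$. The sum vanishes when $|\Gamma|=1$, and wherever $p=0$. Write $\beta_-=\beta^V$ and $\beta_+=\beta^{-W}$, and let $x_t^\pm$ be the orbit of $v_\pm$ through $x$. Near $\mathcal I$ we will see that the following functions are smooth and positive:

$$
K(x)=\sqrt{\det\nabla^2V(a)}\;\exp\int_{-\infty}^0(\beta_--\operatorname{div}v_-)(x_t^-)\,dt,
$$

$$
G(x)=\lim_{T\to\infty}\big(2W(x_T^+)\big)^{-1/2}\exp\int_0^T\beta_+(x_t^+)\,dt.
$$

A *section* is a compact piece $\Pi$ of smooth hypersurface, lying in this neighbourhood of $\mathcal I$, which every instanton meets exactly once, transversally and at an interior point. Pieces of suitable small ellipsoids around $a$ are sections. Let $\mathbf n$ denote the unit normal.

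**Theorem 2.** *There is a rate $k_\varepsilon$, defined in (12), such that for every section $\Pi$*

$$
\boxed{\;k_\varepsilon\sim\frac1{2\pi\,(2\pi\varepsilon)^{(d-1)/2}}\int_\Pi K\,G\,|v_-\cdot\mathbf n|\;e^{-(V+W)/\varepsilon}\,d\mathrm{vol}_\Pi\;}\tag{2}
$$

*and such that the following hold uniformly for $z$ in compact subsets of $\mathcal B\times\Gamma$.*

1. *$k_\varepsilon\,\mathbb E_z\tau=1+O(\varepsilon^N)$ for every $N$.*
2. *$k_\varepsilon\tau$ converges in law to an exponential variable of mean one.*
3. *For every neighbourhood $O$ of $\mathcal O$, there is $c>0$ with $\mathbb P_z(X_\tau\notin O)=O(e^{-c/\varepsilon})$.*
4. *The exit time $\tau_{\mathcal B}$ from the basin satisfies $k_\varepsilon\,\mathbb E_z\tau_{\mathcal B}=\frac12+O(\sqrt\varepsilon)$.*

In the bistable example, part 3 shows that $\tau$ equals the hitting time of the small ball, except with exponentially small probability. Suppose the mean of this hitting time obeys the Arrhenius bound $e^{(\Delta+o(1))/\varepsilon}$, locally uniformly in the starting point. Then the strong Markov property at $\tau$ shows that it satisfies part 1 as well.

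Call an instanton *nondegenerate* if $\nabla^2(V+W)$ has rank $d-1$ along it. Write $\det'$ for the product of the nonzero eigenvalues.

**Corollary 3.**

*(a) If all instantons are nondegenerate, there are finitely many, and $e^{\Delta/\varepsilon}/\mathbb E_z\tau$ has a complete expansion $C_0+C_1\varepsilon+\cdots$ with*

$$
C_0=\frac1{2\pi}\sum_\gamma\frac{K\,G\,|v|}{\sqrt{\det'\nabla^2(V+W)}}(x_\gamma).\tag{3}
$$

*Here $x_\gamma$ is an arbitrary point of the instanton $\gamma$.*

*(b) Suppose there is a unique instanton $\gamma$, ending at $s$, and that $\nabla^2V(\gamma(t))$ tends to an invertible matrix $P_*$ as $t\to\infty$. Then*

$$
\mathbb E_z\tau\sim\frac{2\pi}{\lambda_s}\sqrt{\frac{|\det P_*|}{\det\nabla^2V(a)}}\;\exp\Big(\int_{-\infty}^{\infty}(\operatorname{div}v_--\beta_-)(\gamma(t))\,dt\Big)\,e^{\Delta/\varepsilon}.
$$

*For diffusions, this is the formula of [BR].*

*(c) In all cases, $c\le k_\varepsilon e^{\Delta/\varepsilon}\le C\varepsilon^{-(d-1)/2}$. If $d=2$ and the coefficients are real analytic near $\bar\Omega$, then $k_\varepsilon e^{\Delta/\varepsilon}\sim C\varepsilon^{-1/2+1/(2j)}$ for some $j\in\{1,2,\dots,\infty\}$.*

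Part (a) makes no assumption on how the instanton approaches the saddle. Anomalous prefactors at degenerate instantons, as in (c), were studied formally in [MS1].

Throughout, $c$ and $C$ are positive constants independent of $\varepsilon$. The notation $O(\varepsilon^\infty)$ means $O(\varepsilon^N)$ for every $N$. Functions on $\mathbb R^d\times\Gamma$ are viewed as $\mathbb R^\Gamma$-valued. We write $\langle m,f\rangle=\int m\cdot f\,dx$, and $L^*$ for the adjoint with respect to this pairing.

## 3. The Hamiltonian

### 3.1. Controls

A *control* $\omega=(\rho,w,j)$ consists of a probability vector $\rho$ on $\Gamma$, vectors $w_\sigma$, and a flow $j\in[0,\infty)^E$ with equal inflow and outflow at each vertex (compare [BFG]). Its velocity and cost are

$$
\mathsf f(x,\omega)=\sum_\sigma(\rho_\sigma F_\sigma+\Sigma_\sigma w_\sigma)+\sum_ej_e\nu_e,
$$

$$
\mathsf c(x,\omega)=\sum_\sigma\frac{|w_\sigma|^2}{2\rho_\sigma}+\sum_e\Big(j_e\log\frac{j_e}{\rho_{e^-}r_e}-j_e+\rho_{e^-}r_e\Big),
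$$

with the lower semicontinuous convention when some $\rho_\sigma$ vanishes.

Put $\xi_e=p\cdot\nu_e+\log(R_{e^+}/R_{e^-})$. The flow condition gives $\sum j_e\,p\cdot\nu_e=\sum j_e\xi_e$. Young's inequality then yields

$$
p\cdot\mathsf f-\mathsf c\le\sum_\sigma\rho_\sigma\frac{(MR)_\sigma}{R_\sigma}=H.
$$

Equality holds for $\rho_\sigma=\Lambda_\sigma R_\sigma$, $w_\sigma=\rho_\sigma\Sigma_\sigma^Tp$ and $j_e=\rho_{e^-}r_ee^{\xi_e}$. This $j$ satisfies the flow condition because $\Lambda_\sigma(MR)_\sigma=(\Lambda M)_\sigma R_\sigma$.

Hence $H$ is convex in $p$. Since $\mathsf c$ is convex, lower semicontinuous and superlinear in $\omega$, duality gives

$$
\mathcal L(x,v)=\min\{\mathsf c(x,\omega):\mathsf f(x,\omega)=v\}.\tag{4}
$$

If $\psi$ is a smooth solution of $H(x,\nabla\psi)=0$ near the range of $\phi$, Fenchel's inequality gives

$$
\psi(\phi_{t'})-\psi(\phi_t)\le I(\phi|_{[t,t']}),\quad\text{with equality iff }\dot\phi=H_p(\phi,\nabla\psi(\phi)).\tag{5}
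$$

### 3.2. Conjugation

For smooth $\psi$ and $A$, Taylor's formula gives an expansion in differential operators,

$$
\varepsilon e^{-\psi/\varepsilon}L(e^{\psi/\varepsilon}A)\sim\sum_{j\ge0}\varepsilon^jT_jA,
$$

where

$$
T_0=M(x,\nabla\psi),\qquad T_1=\sum_iM_{p_i}\partial_i+\tfrac12\sum_{i,l}\psi_{il}M_{p_ip_l}.
$$

The operator $T_j$ has order at most $j$ and involves derivatives of $\psi$ of order at most $j+1$.

Suppose $H(x,\nabla\psi)=0$. Then $T_0$ has kernel $\mathbb RR$ and range $\Lambda^\perp$. With $v=H_p(x,\nabla\psi)$ and scalar $\alpha$,

$$
\Lambda\cdot T_1(\alpha R)=v\cdot\nabla\alpha+\beta^\psi\alpha,\qquad R\cdot T_1^*(\alpha\Lambda)=-\operatorname{div}(\alpha v)+\beta^\psi\alpha.\tag{6}
$$

To see this, differentiate $MR=HR$ once and twice in $p$. This gives $\Lambda\cdot M_{p_i}R=H_{p_i}$ and

$$
\Lambda\cdot(M_{p_ip_l}R+M_{p_i}R_{p_l}+M_{p_l}R_{p_i})=H_{p_ip_l}+\Lambda\cdot(H_{p_i}R_{p_l}+H_{p_l}R_{p_i}).
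$$

Contract with $\psi_{il}/2$ and use $\sum_i\psi_{il}H_{p_i}=-H_{x_l}$. This proves the first identity in (6), and the second is its adjoint.

Taylor's formula also gives a bound for arbitrary $\psi$, possibly depending on $\varepsilon$. If $h=R(x,\nabla\psi)e^{\psi/\varepsilon}$, then

$$
|Lh-\varepsilon^{-1}H(x,\nabla\psi)h|\le Ch,\tag{7}
$$

where $C$ depends only on bounds for $\nabla\psi$, $\nabla^2\psi$ and $\varepsilon\nabla^3\psi$.

### 3.3. The large deviation upper bound

Let $\mathcal F$ be a uniformly closed set of càdlàg curves on $[0,T]$, all of which meet a fixed bounded set. Then

$$
\limsup_{\varepsilon\to0}\varepsilon\log\sup_z\mathbb P_z(X\in\mathcal F)\le-\inf_{\mathcal F}I.\tag{8}
$$

We recall the standard proof [DEW, FGR]. For smooth $p(\cdot)$, let

$$
J_p(\phi)=[p\cdot\phi]_0^T-\int_0^T\big(\dot p\cdot\phi+H(\phi,p)\big)\,dt.
$$

These functionals are continuous, and their supremum is $I$. Applying (7) to $\psi=p(t)\cdot x$ produces a positive supermartingale, which gives $\mathbb E_ze^{J_p(X)/\varepsilon}\le C_p$ uniformly in $z$. For constant $p$, the same supermartingales and Doob's inequality give exponential tightness of $X-X_0$. Covering compact sets by finitely many sets $\{J_p>\eta\}$, with $\eta<\inf_{\mathcal F}I$, proves (8).

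The action is lower semicontinuous and $\mathcal L$ is uniformly superlinear. So paths of bounded action have locally uniformly convergent subsequences, and the action does not increase in the limit.

## 4. Instantons: proof of Theorem 1

### 4.1. Near the equilibria

At an equilibrium of $b$, put $J=b'$. The linearization of the Hamiltonian flow there is $\dot x=Jx+Dp$, $\dot p=-J^Tp$, which is hyperbolic. Let $\mathcal M_-$ be the unstable manifold of $(a,0)$, and $\mathcal M_+$ the union of the stable manifolds of the points $(s,0)$. They are Lagrangian and lie in $\{H=0\}$.

A piece of $\mathcal M_-$ that projects diffeomorphically to $x$-space is the graph of $\nabla\tilde V$, where $\tilde V(x)$ is the action of the projected orbit from $a$ to $x$. Similarly, such a piece of $\mathcal M_+$ is the graph of $-\nabla\tilde W$, where $\tilde W(x)$ is the action from $x$ to $S$.

**The sink.** The tangent space of $\mathcal M_-$ at $(a,0)$ is $\{x=C_ap\}$, where $JC_a+C_aJ^T+D=0$. By (H2), $C_a$ is positive definite. This gives a local solution $V_0$ with Hessian $C_a^{-1}$ at $a$. Its characteristic field has linearization $J+DC_a^{-1}=-C_aJ^TC_a^{-1}$, so $a$ is a source for that field. By (5), $V=V_0$ near $a$, and $V$ is bounded below by a positive constant outside every neighbourhood of $a$.

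Fix a positive definite quadratic form $Y$ in $x-a$ and a small $\delta_0>0$ with the following properties. With $U_j=\{V<j\delta_0\}$, we have $\bar U_3\subset\mathcal B$, $V=V_0$ near $\bar U_3$, and

$$
v_-\cdot\nabla Y\ge cY\quad\text{on }U_3.\tag{9}
$$

The sets $U_j$, $j\le3$, are backward invariant under $v_-$, and $\Delta\ge3\delta_0$.

**The saddles.** The subspace $\{p=-(n_s\cdot x)n_s\}$ is invariant for the linearized flow at $(s,0)$. The eigenvalues on it are $-\lambda_s$ and the stable eigenvalues of $J$, so it is the tangent space of $\mathcal M_+$. This gives a local solution $W_0$ with Hessian $n_sn_s^T$ at $s$, and $s$ is a sink for its characteristic field.

Both $W_0$ and $\nabla W_0$ vanish on the local stable manifold of $b$. Hence $W_0=\ell^2/2$, where $\ell$ is smooth and vanishes exactly on that manifold. Choose signs so that $\nabla\ell(s)=n_s$ and $\ell>0$ on the outgoing branch. Near $s$ we then have $\mathcal B=\{\ell<0\}$, while orbits of $b$ starting in $\{\ell>0\}$ leave $\bar\Omega$.

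### 4.2. Compactness

We use three facts.

**(A)** *If $\mathcal K\subset\bar\Omega\setminus(\{a\}\cup S)$ is compact, the least action of a path staying in $\mathcal K$ for time $T$ tends to infinity with $T$.*

Otherwise there would be arbitrarily long pieces with arbitrarily small action. A limit of these would be a forward orbit of $b$ in $\mathcal K$, contrary to (H1).

**(B)** *At an infinite end, a path of finite action converges to $a$ or to a point of $S$.*

If it accumulates at $a$, it converges by (5) applied to $V_0$. If not, it accumulates at some $s\in S$ by (A). Suppose it does not converge to $s$. Then it passes repeatedly from arbitrarily near $s$ to a fixed small sphere around $s$. Its translates converge to a complete unstable branch of $s$ that stays in $\bar\Omega$ and away from $a$. This contradicts (H1).

**(C)** *Let $\phi_n\to\phi$ locally uniformly. If the $\phi_n$ come from $a$ and $\phi$ comes from $S$, then $\liminf I(\phi_n)\ge I(\phi)+\Delta$. The same holds if the $\phi_n$ go to $S$ and $\phi$ goes to $a$. If both happen, the loss is at least $2\Delta$.*

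Indeed, going from $a$ to a point $x$ near $S$ costs at least $\Delta-W_0(x)$. Going from a point $x$ near $a$ to $S$ costs at least $\Delta-V_0(x)$.

**Existence of instantons.** Take paths $\gamma_n$ from $a$ to $S$ with $I(\gamma_n)\to\Delta$ and $\gamma_n(0)\to x\notin\{a\}\cup S$. Let $\gamma$ be a limit. By (C), it cannot have two wrong ends. With one wrong end, it would be a nonconstant orbit of $b$ from $a$ to $a$ or from $S$ to $S$, which is impossible. So $\gamma$ is an instanton. This proves existence, and also the compactness of $\mathcal I\cup\{a\}\cup S$.

**The identity $W=W_0$ near $S$.** Clearly $W\le W_0$. Suppose $x_n\to s$ and there are paths from $x_n$ to $S$ with action less than $W_0(x_n)$. By (5), they leave a fixed small ball around $s$. Translated to their exit times, they converge to an unstable branch contained in $\bar\Omega$. This branch goes to $a$, so (C) contradicts $W_0(x_n)\to0$.

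### 4.3. No conjugate points

**Lemma 4.** *Let $\gamma$ be an instanton contained in $\Omega$. Near each $\gamma(t)$ there are smooth functions $\bar V_t\ge V$ and $\bar W_t\ge W$, with equality at $\gamma(t)$. Their first two derivatives at $\gamma(t)$ are locally bounded in $t$.*

*Proof.* By (4) and measurable selection, $\gamma$ is driven by a control $\omega(t)$ whose cost is its action. This control is locally integrable. Hence the flow $\varphi_{r,t}$ of $\dot x=\mathsf f(x,\omega(\cdot))$, from time $t$ to time $r$, is smooth in $x$ with locally bounded derivatives. The $x$-derivatives of $\mathsf c$ are $O(1+|j|)$.

For $t$ in a compact interval, choose an earlier time $t_1$ with $\gamma(t_1)\in U_1$, and put

$$
\bar V_t(x)=V_0(\varphi_{t_1,t}x)+\int_{t_1}^t\mathsf c(\varphi_{r,t}x,\omega(r))\,dr.
$$

This bounds the action of a path from $a$ to $x$. Equality with $V$ holds at $\gamma(t)$ because pieces of an instanton are optimal. The function $\bar W_t$ is defined in the same way, forward in time, with terminal cost $W_0$. ∎

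**Lemma 5.** *An instanton $\gamma$ contained in $\Omega$ is the projection of a Hamiltonian orbit $(\gamma,p)$ in $\mathcal M_-\cap\mathcal M_+$. Along this orbit, both manifolds project locally diffeomorphically.*

*Proof.* For large $t$, optimality and (5) show that $\gamma$ is a characteristic of $W_0$. Let $(t_*,\infty)$ be the maximal interval on which $\gamma$ lifts to an orbit in $\mathcal M_+$ along which $\mathcal M_+$ projects locally diffeomorphically. Suppose $t_*>-\infty$.

For $t>t_*$, let $\tilde W_t$ be the local generating function. Near $\gamma(t)$,

$$
\tilde W_t\ge W\ge\Delta-V\ge\Delta-\bar V_t,
$$

with equalities at $\gamma(t)$. By Lemma 4, as $t\downarrow t_*$, the momentum $p(t)$ is bounded and $P(t)=-\nabla^2\tilde W_t(\gamma(t))$ is bounded above.

This matrix satisfies the Riccati equation

$$
\dot P=-H_{xx}-H_{xp}P-PH_{px}-PH_{pp}P.\tag{10}
$$

Since $H_{pp}\ge0$, backward in time $P$ dominates the solution of the linear equation obtained by dropping the last term. So $P$ is also bounded below. Therefore the lift and the graph property extend to $t_*$.

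For $t<t_*$ close to $t_*$,

$$
I(\gamma|_{[t,t_*]})=W(\gamma(t))-W(\gamma(t_*))\le\tilde W_{t_*}(\gamma(t))-\tilde W_{t_*}(\gamma(t_*)).
$$

So equality holds in (5), and the lift extends beyond $t_*$. This contradiction shows that $t_*=-\infty$.

For very negative $t$, the smooth function $V_0+\tilde W_t$ has a minimum at $\gamma(t)$. Thus $p=\nabla V_0(\gamma)$ there, and the orbit lies in $\mathcal M_-$.

For the graph property of $\mathcal M_-$, argue forward in time. The inequality $\tilde V_t\ge\Delta-\bar W_t$ bounds the Hessian of $\tilde V_t$ below, and (10) bounds it above. So this Hessian cannot blow up in finite time. ∎

Lemma 5 has the following consequence.

**(D)** *A path from $a$ that reaches $\partial\mathcal B$ at a finite time has action greater than $\Delta$.*

Suppose not. Stop the path at its first point on $\partial\mathcal B$ and continue along the orbit of $b$. That orbit stays in $\bar{\mathcal B}\subset\bar\Omega$, and by (H3) it avoids $\partial\Omega$. It therefore tends to $S$. We obtain an instanton in $\Omega$ whose tail has zero action, so $p=0$ on the tail. The set $\{p=0\}$ is invariant, so $\Delta=0$, a contradiction.

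In particular every instanton lies in $\mathcal B$, and Lemma 5 applies to all of them. An instanton cannot pass through $a$, since its past would then have zero action and its lift would be the equilibrium $(a,0)$.

### 4.4. Smoothness of $V$ and $W$

Let $x=\gamma(0)\in\mathcal I$. Any minimizer for $W(x)$, joined to the past of $\gamma$, is an instanton. Its lift agrees with that of $\gamma$ near $-\infty$, hence everywhere. So the minimizer is unique.

It follows that $\gamma$ is injective, since otherwise it would be eventually periodic. By Lemma 5, a piece of $\mathcal M_+$ therefore defines one smooth function $\tilde W\ge W$ near $\gamma([0,T])$. Choose $T$ so large that $\tilde W=W$ near $\gamma(T)$.

Suppose $x_n\to x$ and there are paths $\phi_n$ from $x_n$ to $S$ with $I(\phi_n)<\tilde W(x_n)$. We have $W(x)=\Delta-V(x)<\Delta$. So by (C), any limit of the $\phi_n$ goes to $S$. It is a minimizer, hence equals $\gamma$. For large $n$, (5) then gives

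$$
I(\phi_n)\ge\tilde W(x_n)-\tilde W(\phi_n(T))+W(\phi_n(T))=\tilde W(x_n),
$$

a contradiction. Thus $W=\tilde W$ near $x$.

The same argument with time reversed, using $V(x)<\Delta$, shows that $V=\tilde V$ near $x$. Finally, $\gamma$ is a nonconstant orbit of the smooth field $v_+$, so $v\ne0$. This proves Theorem 1. ∎

**The domain of $W$.** Let $N_S$ be a small open neighbourhood of $S$, forward invariant under $v_+$. Add to it all points whose forward $v_+$-orbit stays in the open subset of $\Omega$ where $W$ is a smooth solution, and enters $N_S\cap\{\ell<0\}$. The resulting set $N_W$ is open and forward invariant, and it contains $\mathcal I\cup S$. On the added points $W>0$, and we extend $\ell$ by $\ell=-\sqrt{2W}$. Then $\ell<0$ on $N_W\cap\mathcal B$.

From (1) and §4.1,

$$
\beta_-(a)=-\operatorname{tr}b'(a)=\operatorname{div}v_-(a),\qquad\beta_+(s)=-\lambda_s.
$$

Also $(v_+\cdot\nabla\ell)/\ell$ is smooth and equals $-\lambda_s$ at $s$. The flows $x^-_{-t}$ and $x^+_t$ converge exponentially as $t\to\infty$, together with all their $x$-derivatives. Hence $K$ and $G$ are well defined, smooth and positive, and they solve

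$$
\operatorname{div}(Kv_-)=\beta_-K,\qquad v_+\cdot\nabla G+\beta_+G=0.\tag{11}
$$

### 4.5. The cost of all other points

Let $\mathsf d(x,y)$ be the limit, as $\delta\to0$, of the infimum of the action of paths from $B_\delta(x)$ to $B_\delta(y)$. Write $\mathsf d(S,y)=\min_{s\in S}\mathsf d(s,y)$, and put

$$
\underline V(y)=\min\{\mathsf d(a,y),\ \Delta+\mathsf d(S,y)\}.
$$

**Lemma 6.**

1. *If $y\in\bar\Omega\setminus(\mathcal B\cup\mathcal O)$, then $\mathsf d(S,y)>0$ and $\underline V(y)>\Delta$.*
2. *If $y\in\mathcal O$, then $\underline V(y)\ge\Delta$.*
3. *If $y\in(N_W\cap\mathcal B)\setminus(\mathcal I\cup\{a\})$, then $\underline V(y)+W(y)>\Delta$.*

*Proof.* Take limits of almost optimal paths ending at time $0$. If $\mathsf d(S,y)=0$, then $y$ has a backward orbit in $\bar\Omega$. By (B) and (H1), $y\in\mathcal B\cup\mathcal O$.

Paths starting near $a$ can be extended to come from $a$ at vanishing cost. So, when $\underline V(y)<\infty$, (B) and (C) give two possibilities:

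- some path from $a$ to $y$ has action at most $\underline V(y)$; or
- $\underline V(y)\ge\Delta+\mathsf d(S,y)$.

Parts 1 and 2 now follow from (D). In part 3, $W(y)$ is positive and is attained by the $v_+$-orbit. The second possibility gives the claim at once. In the first, joining the two paths gives a path from $a$ to $S$ through $y$. It is not an instanton, so its action exceeds $\Delta$. ∎

## 5. Two approximate solutions and their pairing

**Lemma 7.** *On $U_3$ there is a function $m=(2\pi\varepsilon)^{-d/2}e^{-V/\varepsilon}m_\varepsilon$, with a $C^\infty$ expansion $m_\varepsilon\sim K\Lambda+\varepsilon m_1+\cdots$, such that*

$$
L^*m=O(\varepsilon^\infty)e^{-V/\varepsilon}\ \text{ on }\bar U_2,\qquad\langle m,1_{U_2}\rangle=1.
$$

*Proof.* By (6) and (11), we can choose $m_1$ so that the conjugated expression $\varepsilon L^*m$ vanishes at orders $0$ and $1$.

Suppose its first nonzero term is $\varepsilon^{j+1}\varrho$, with $j\ge1$. If $\chi$ is a cutoff equal to one near $a$, then $\langle L^*m,\chi\rangle=\langle m,L\chi\rangle$ is exponentially small. Laplace's method therefore gives $\mathbf 1\cdot\varrho(a)=0$, that is, $(R\cdot\varrho)(a)=0$.

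Consequently

$$
\alpha(x)=\int_{-\infty}^0(R\cdot\varrho/K)(x_t^-)\,dt
$$

is smooth and solves $Kv_-\cdot\nabla\alpha=R\cdot\varrho$. By (6), adding $\varepsilon^j\alpha K\Lambda$ to the amplitude makes the residual orthogonal to $R$. The residual then lies in the range of $T_0^*$, and a correction of order $\varepsilon^{j+1}$ removes it.

Iterate, sum the series by Borel's lemma, and divide by the total mass, which is $1+O(\varepsilon)$. ∎

Let $\Phi$ be the standard normal distribution function. The next lemma adapts the classical error-function ansatz [BEGK, BLM].

**Lemma 8.** *On $N_W$ there is a function*

$$
q=\Phi(\ell/\sqrt\varepsilon)\,\mathbf 1+\sqrt{\varepsilon/2\pi}\;e^{-W/\varepsilon}B_\varepsilon,\qquad B_\varepsilon\sim B_0+\varepsilon B_1+\cdots,
$$

*such that $q>0$ and $Lq=O(\varepsilon^\infty)q$ on each compact set, for small $\varepsilon$. On $\{\ell<0\}$ it has a $C^\infty$ expansion*

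$$
q\sim\sqrt{\varepsilon/2\pi}\;e^{-W/\varepsilon}(GR+\varepsilon q_1+\cdots).
$$

*Proof.* We have $\nabla\Phi(\ell/\sqrt\varepsilon)=(2\pi\varepsilon)^{-1/2}e^{-W/\varepsilon}\nabla\ell$. Writing the jump differences as integrals of this gradient, we get

$$
\varepsilon L\Phi(\ell/\sqrt\varepsilon)\sim\sqrt{\varepsilon/2\pi}\;e^{-W/\varepsilon}(g_0+\varepsilon g_1+\cdots)
$$

with smooth $g_j$. Take $\psi=-W$ in §3.2. Where $\ell\neq0$, the Gaussian tail expansion shows that $g_0=-T_0\mathbf 1/\ell$. By continuity, $\Lambda\cdot g_0=0$ everywhere.

We solve $\sum_{i\le j}T_iB_{j-i}=-g_j$ recursively. The equation for $j=0$ is solvable by the identity just proved. Each equation determines $B_j$ up to a term $\alpha R$. By (6), solvability of the next equation reads $v_+\cdot\nabla\alpha+\beta_+\alpha=\varphi$, with $\varphi$ smooth and known. Since $\beta_+<0$ on $S$, it has the smooth solution

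$$
\alpha(x)=-\int_0^\infty\varphi(x_t^+)\exp\Big(\int_0^t\beta_+(x_r^+)\,dr\Big)dt.
$$

Borel summation gives $Lq=O(\varepsilon^\infty)e^{-W/\varepsilon}$.

On $\{\ell<0\}$, the leading amplitude of $q$ is $\mathbf 1/|\ell|+B_0$. It must have the form $\alpha R$ with $v_+\cdot\nabla\alpha+\beta_+\alpha=0$. Moreover $|\ell|\alpha\to1$ at $S$. Hence $\alpha=G$.

Finally, $q\ge c\sqrt\varepsilon\,e^{-W/\varepsilon}$ on compact sets. Where $|\ell|$ is small, this follows from $\Phi(y)\ge\Phi'(y)/(1+|y|)$. Elsewhere it follows from $G>0$ if $\ell<0$, and from $q\to1$ if $\ell>0$. ∎

### Definition of the rate

Choose $0<y_1<y_2$ with $\{Y\le2y_2\}\subset U_1$. Let $\theta=\theta_0(Y)$, where $\theta_0$ is smooth and nondecreasing, equal to $0$ below $y_1$ and to $1$ above $y_2$.

Let $N_O$ be the open set of points whose forward $b$-orbit leaves $\bar\Omega$. Choose nonnegative $\chi_1\in C_c^\infty(N_W)$ and $\chi_2\in C_c^\infty(N_O)$ such that $\chi_1+\chi_2=1$ near the compact set $(\mathcal I\cap\{Y\ge y_1/2\})\cup\mathcal O$. Since $\mathcal O\setminus S\subset N_O$, we can arrange that $\ell>0$ on $\operatorname{supp}\chi_1\cap(\mathcal O\setminus S)$. Define

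$$
u=\theta\chi_1q+\chi_2,\qquad g=\chi_1\big(L(\theta q)-\theta Lq\big),\qquad k_\varepsilon=\langle m,g\rangle.\tag{12}
$$

The function $g$ is supported in a fixed compact subset of $U_1\cap N_W$. It equals $\sqrt{\varepsilon/2\pi}\,e^{-W/\varepsilon}$ times an amplitude with a complete expansion, whose leading term is $\chi_1G\sum_i(\partial_i\theta)M_{p_i}R$. Therefore

$$
k_\varepsilon=\frac1{2\pi(2\pi\varepsilon)^{(d-1)/2}}\int A_\varepsilon\,e^{-(V+W)/\varepsilon}dx.\tag{13}
$$

Here $A_\varepsilon\sim A_0+\varepsilon A_1+\cdots$ is compactly supported, and $A_0=KG\,v\cdot\nabla\theta$ on $\mathcal I$. On the support, $V+W=\Delta$ exactly on $\mathcal I$.

### Proof of (2)

Put

$$
\bar v=\int_0^1H_p\big(x,\nabla V-t\nabla(V+W)\big)\,dt.
$$

Then $\bar v\cdot\nabla(V+W)=H(x,\nabla V)-H(x,-\nabla W)=0$. So the flow of $\bar v$ preserves $V+W$ exactly.

On $\mathcal I$ we have $\bar v=v$ and, by (1),

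$$
\operatorname{div}\bar v=\operatorname{div}v_--\tfrac12\operatorname{tr}\big(H_{pp}\nabla^2(V+W)\big)=\operatorname{div}v_--\beta_-+\beta_+.
$$

With (11), this gives $\operatorname{div}(KG\bar v)=0$ on $\mathcal I$.

Let $\mathcal J(\Pi)$ be the integral in (2). It is at least $c\varepsilon^{(d-1)/2}e^{-\Delta/\varepsilon}$, so only an arbitrarily small neighbourhood of $\mathcal I$ contributes to its asymptotics. The flow of $\bar v$ maps any section diffeomorphically onto any other near $\mathcal I$. This map preserves the phase. It preserves the measure $KG|v_-\cdot\mathbf n|\,d\mathrm{vol}$ up to a continuous factor equal to one on $\mathcal I$. Hence $\mathcal J(\Pi)\sim\mathcal J(\Pi')$ for any two sections.

By (9), and because $V$ is nondecreasing along instantons, the parts $\Pi_y$ of the ellipsoids $\{Y=y\}$ near $\mathcal I$ are sections for $y\in[y_1/2,2y_2]$. The equivalence just proved is uniform in such $y$. By the coarea formula, the integral in (13) equals

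$$
\int\theta_0'(y)\mathcal J(\Pi_y)\,dy+o(1)\int_{y_1/2}^{2y_2}\mathcal J(\Pi_y)\,dy\sim\mathcal J(\Pi).
$$

This proves (2). In particular,

$$
c\le k_\varepsilon e^{\Delta/\varepsilon}\le C\varepsilon^{-(d-1)/2}.\tag{14}
$$

## 6. A Poisson equation in the well

We will show that $Lu$ is essentially $g$. The following proposition lets us replace $g$ by its average $k_\varepsilon$. It needs neither transition densities nor mixing in total variation. Put

$$
\mathcal E=e^{V/\varepsilon}1_{U_2}.
$$

**Proposition 9.** *Let $\mathcal K\subset U_1$ be compact, and let $\psi$ be smooth with $\psi\le V$ near $\mathcal K$. Let $A$ be supported in $\mathcal K$ and bounded in $C^\infty$ uniformly in $\varepsilon$. Put $\varphi=Ae^{\psi/\varepsilon}$. For every $N$ there is a smooth $f$, compactly supported in $U_2$, with*

$$
|f|\le C_N\varepsilon^{-1-d/2}\mathcal E,\qquad\big|Lf-\varphi+\langle m,\varphi\rangle1_{U_2}\big|\le C_N\varepsilon^N\mathcal E.
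$$

*Proof.* It suffices to prove this with some constant $\bar\varphi$ in place of $\langle m,\varphi\rangle$, and with $f$ supported in a compact subset of $U_2$ independent of $\varepsilon$. Indeed, pairing with $m$ and using Lemma 7 then gives $\bar\varphi=\langle m,\varphi\rangle+O(\varepsilon^{N-d/2})$.

**Step 1: reduction to one wave packet.** Choose a nonnegative $\Theta\in C_c^\infty(\mathbb R^d)$ equal to $V-\psi$ near $\mathcal K$. Choose $\mu>0$ with $\nabla^2\Theta+\mu\ge1$, and put $\Theta_{x'}(x)=\Theta(x)+\mu|x-x'|^2/2$. Then

$$
\varphi=\Big(\frac\mu{2\pi\varepsilon}\Big)^{d/2}\int A\,e^{(V-\Theta_{x'})/\varepsilon}\,dx'.
$$

Each $\Theta_{x'}$ has a unique minimum point $y$, and its minimum is nonnegative. The $x'$ for which $y\notin\bar U_1$ contribute $O(\varepsilon^\infty)\mathcal E$ in total. The remaining $x'$ form a bounded set.

It therefore suffices to treat phases satisfying

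$$
V-\psi\ge\tfrac12|x-y|^2,\qquad\psi(y)=V(y),\qquad y\in\bar U_1,
$$

and to obtain $|f|\le C\varepsilon^{-1}\mathcal E$ for them. The construction below is continuous in the data. Its estimates are uniform for $y\in\bar U_1$ and $(A,\psi)$ bounded in $C^\infty$, so we can integrate over $x'$.

**Step 2: propagating the phase.** Let $\dot y_t=-v_-(y_t)$ with $y_0=y$. Then $y_t$ stays in $\bar U_1$ and tends to $a$ exponentially. Consider

$$
\partial_t\psi_t=H(x,\nabla\psi_t),\qquad\psi_0=\psi.
$$

The curve $(y_t,\nabla V(y_t))$ is a characteristic, and $\psi_t(y_t)=V(y_t)$. Differentiating the equation twice shows that $\nabla^2(V-\psi_t)(y_t)=C_t^{-1}$, where

$$
\dot C_t=-v_-'(y_t)C_t-C_t\,v_-'(y_t)^T+H_{pp}(y_t,\nabla V(y_t)).
$$

The solution of this linear equation is positive definite for all $t\ge0$. So no caustic occurs on this characteristic, and $\psi_t$ exists and is smooth near the whole curve $\{(t,y_t):t\ge0\}$.

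The matrix $-v_-'(a)$ is stable, and $C_a$ solves the limiting stationary equation. Hence $C_t\to C_a$ exponentially.

Call a function of $(t,x)$ *decaying* if it and each of its derivatives tend to zero exponentially at $(t,y_t)$. We claim that $\psi_t$ is decaying. For $x$-derivatives of order at most two, this has just been shown.

Let $\pi_j(t)$ be the homogeneous Taylor polynomial of degree $j$ of $\psi_t$, in the variable $\xi=x-y_t$. For $j\ge3$ the equation gives

$$
\dot\pi_j=(J_t\xi)\cdot\nabla\pi_j+\text{source}.\tag{15}
$$

Here $J_t$ is the Jacobian of $H_p(x,\nabla\psi_t(x))$ at $y_t$, so $J_t\to b'(a)$. The source is a smooth function of $y_t,\pi_1,\dots,\pi_{j-1}$. It vanishes when these polynomials do, because $H(x,0)=0$.

The eigenvalues of the limiting operator in (15) are sums of $j$ eigenvalues of $b'(a)$, so they have negative real part. By induction, every $\pi_j$ decays exponentially. Time derivatives are then controlled by the equation. This proves the claim.

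**Step 3: propagating the amplitude.** Let $\alpha$ be a smooth scalar function near $y$. We seek a formal solution $e^{\psi_t/\varepsilon}\sum_i\varepsilon^iA_i$ of $\partial_th=Lh$. With $T_j,H,R,\Lambda$ computed from $\psi_t$, the equations are

$$
(T_0-H)A_i=\partial_tA_{i-1}-\sum_{j=1}^iT_jA_{i-j},\qquad A_{-1}=0.
$$

Write $A_i=\alpha_iR+A_i^\perp$ with $\Lambda\cdot A_i^\perp=0$. The $i$-th equation determines $A_i^\perp$. Solvability of the next one reads

$$
\partial_t\alpha_i=H_p\cdot\nabla\alpha_i+\tilde\beta\alpha_i+s_i,\tag{16}
$$

where

$$
\tilde\beta=\Lambda\cdot(T_1-\partial_t)R,\qquad s_i=\Lambda\cdot\Big((T_1-\partial_t)A_i^\perp+\sum_{j=2}^{i+1}T_jA_{i+1-j}\Big).
$$

Solve (16) along characteristics, with initial values $\alpha_0=\alpha$ and $\alpha_i=0$ for $i\ge1$.

We claim that $A_i-\bar\alpha_i\mathbf 1$ is decaying for some constant $\bar\alpha_i$. By Step 2, $R-\mathbf 1$ is decaying. So is each $T_j\mathbf 1$, since $L\mathbf 1=0$. Hence $\tilde\beta$ is decaying. By induction on $i$, so are $A_i^\perp$ and $s_i$.

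Along the curve, (16) says $\frac d{dt}\alpha_i(t,y_t)=\tilde\beta\alpha_i+s_i$. Thus $\alpha_i(t,y_t)$ converges exponentially to a constant $\bar\alpha_i$. The Taylor polynomials of $\alpha_i$ of degree $j\ge1$ satisfy linear equations with the same stable limiting operator as in (15). Their sources decay, by induction on $j$. This proves the claim.

**Step 4: truncation.** Let the superscript $[n]$ denote the Taylor polynomial of degree $n$ at $y_t$. Put

$$
h_t=\chi(\xi)\,e^{\psi_t^{[n]}/\varepsilon}\sum_{i\le n}\varepsilon^iA_i^{[n]}.
$$

Here $\chi$ equals one near $0$. Its support is so small that, for all $t$, we have $V-\psi_t^{[n]}\ge c|\xi|^2$ near it and $h_t$ is supported in a fixed compact subset of $U_2$. Uniformly in $t\ge0$,

$$
|(\partial_t-L)h_t|\le C\varepsilon^{-1}(|\xi|+\varepsilon)^n\,e^{-c|\xi|^2/\varepsilon}\,\mathcal E\le C\varepsilon^{n/2-1}\mathcal E.
$$

By Steps 2 and 3, $h_{1/\varepsilon}$ is a constant multiple of $\chi(\xi)$, up to $O(\varepsilon^\infty)$. At that time $V\ge c$ wherever $\chi\ne1$. So

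$$
h_{1/\varepsilon}=\mathrm{const}\cdot1_{U_2}+O(\varepsilon^\infty)\mathcal E.
$$

Taking $n$ large, the function $f_0=-\int_0^{1/\varepsilon}h_t\,dt$ satisfies $|f_0|\le C\varepsilon^{-1}\mathcal E$ and

$$
Lf_0=\chi\,(\alpha R+O(\varepsilon))\,e^{\psi/\varepsilon}-\mathrm{const}\cdot1_{U_2}+O(\varepsilon^N)\mathcal E.
$$

The term $O(\varepsilon)$ is understood in $C^\infty$.

**Step 5: general amplitudes.** Near $y$, the matrix $T_0=M(x,\nabla\psi)$ is invertible on $\Lambda^\perp$, because $0$ is a simple eigenvalue at $y$. So $A=\alpha R+T_0B$ near $y$, with smooth $\alpha$ and $B$. Cutting off away from $y$ costs only $O(\varepsilon^\infty)\mathcal E$. Hence

$$
L\big(f_0+\varepsilon\chi Be^{\psi/\varepsilon}\big)=(A-\varepsilon A')e^{\psi/\varepsilon}-\mathrm{const}\cdot1_{U_2}+O(\varepsilon^N)\mathcal E,
$$

with $A'$ bounded in $C^\infty$. Repeat the construction with $A'$ in place of $A$, $N$ times, and add the results with the corresponding powers of $\varepsilon$. ∎

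## 7. Probabilistic estimates

Put $t_0=\varepsilon^{-3}$. For a large constant $\kappa$, define the *core* $\mathcal C=\{Y\le\kappa^2\varepsilon\}\times\Gamma$, and let $\zeta$ be its hitting time.

**Lemma 10.** *If $\kappa$ is large enough, then for $z\in\mathcal C$ and $t\le t_0$,*

$$
\mathbb E_z\big[e^{\min(V(X_t),3\delta_0)/\varepsilon};\,t<\tau\big]\le C\varepsilon^{-\kappa-3}.
$$

*From a compact subset of $\mathcal B\times\Gamma$, the process reaches $\mathcal C$ before time $C/\varepsilon$ and before leaving $\mathcal B$, with probability $1-O(e^{-c/\varepsilon})$.*

*Proof.* Let $\psi=V-\kappa\varepsilon\log(Y+\kappa^2\varepsilon)$ and $h=R(x,\nabla\psi)e^{\psi/\varepsilon}$. The constant in (7) is independent of $\kappa\ge1$. Taylor's formula and (9) give, on $U_3$,

$$
H(x,\nabla\psi)\le-(c\kappa-C)\,\varepsilon\,\frac Y{Y+\kappa^2\varepsilon}.
$$

Fix $\kappa$ large. Then $Lh\le-h$ in $U_3$ outside the core, and $Lh\le C\varepsilon^{-\kappa}$ in the core. Also

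$$
c\,e^{V/\varepsilon}\le h\le C\varepsilon^{-\kappa}e^{V/\varepsilon}.
$$

Dynkin's formula, stopped on leaving $U_3$, gives the first assertion.

The process $e^th(Z_t)$ is a supermartingale until $Z$ reaches the core or leaves $U_3$. So from $U_1$, the core is reached before time $3\delta_0/\varepsilon$ and before leaving $U_3$, except with probability $C\varepsilon^{-\kappa}e^{-2\delta_0/\varepsilon}$. From a compact subset of $\mathcal B$, (8) shows that the process follows the flow of $b$ into $U_1$, except with exponentially small probability. ∎

**Lemma 11.**

1. *For $y\in\bar\Omega$ and $\eta<\underline V(y)$, there is a neighbourhood of $y$ which the process started in $\mathcal C$ visits before time $\tau\wedge2t_0$ with probability $O(e^{-\eta/\varepsilon})$.*
2. *For small $\varepsilon$, $\sup_z\mathbb P_z(\zeta\wedge\tau>C/\varepsilon)\le\frac12$. Consequently $\mathbb E_z(\zeta\wedge\tau)=O(1/\varepsilon)$ and $\mathbb P_z(\zeta\wedge\tau>t_0)\le e^{-\varepsilon^{-3/2}}$.*

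*Proof.* We begin with a general bound. Let $\mathcal K\subset\bar\Omega\setminus(\{a\}\cup S)$ be compact. A *crossing* is a piece of trajectory that stays in $\mathcal K$ and goes from one given closed set to another. Suppose $\eta$ is less than the infimum of the action of crossings. Then, from any starting point, a crossing occurs before time $\varepsilon^{-4}$ with probability $O(e^{-\eta/\varepsilon})$.

To see this, use (A) to choose $T$ such that staying in $\mathcal K$ for time $T$ costs more than $\eta$. If a crossing occurs, then some window $[j,j+T+1]$, with $j\le\varepsilon^{-4}$ an integer, contains a crossing or such a stay. Apply (8) to each window and sum.

*Part 1.* The case $y=a$ is trivial. Let $y\notin\{a\}\cup S$, and let $\mathcal K$ be $\bar\Omega$ minus the open $\delta/2$-balls around $a$ and $S$. The jumps of $X$ are $O(\varepsilon)$. So a visit to $B_\delta(y)$ requires one of the following:

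- a crossing from $\bar B_\delta(a)$ to $\bar B_\delta(y)$;
- a crossing from $\bar B_\delta(a)$ to $\bar B_\delta(S)$, followed later by one from $\bar B_\delta(S)$ to $\bar B_\delta(y)$.

As $\delta\to0$, the three costs have lower limits at least $\mathsf d(a,y)$, $\Delta$ and $\mathsf d(S,y)$. In the second case the probabilities multiply, by the strong Markov property at the first completion of the first crossing. For $y\in S$, only the crossing from $a$ to $S$ is needed.

*Part 2.* Take $\psi=-W$ near $s\in S$. By (6), we can choose $R_1$ with $T_0R_1+T_1R=\beta_+R$. The function $h=(R+\varepsilon R_1)e^{-W/\varepsilon}$ then satisfies $Lh\le-\frac12\lambda_sh$ on a small ball $B_r(s)$. So the process leaves this ball by time $C/\varepsilon$ with probability tending to one.

By Lemma 6, $\mathsf d(S,\cdot)>0$ on $\partial B_r(s)\cap\{\ell=0\}$. If the process starts in $B_\delta(s)$ with $\delta$ small, the crossing bound shows that its exit point avoids a fixed neighbourhood of this set, with probability tending to one. From the remaining exit points, the flow of $b$ enters $U_1$ or leaves $\bar\Omega$ in bounded time.

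By (H1) and compactness, from every point of $\bar\Omega$ the flow enters $U_1\cup B_\delta(S)$ or leaves $\bar\Omega$ in bounded time. By (8), the process follows the flow over bounded times. Lemma 10 now gives the first assertion. The other two follow by iterating it. ∎

For a bounded function $\varphi$ on $\Omega\times\Gamma$, define the seminorm

$$
[\varphi]=\sup_{z\in\mathcal C,\ t\le t_0}\mathbb E_z\big[|\varphi(Z_t)|;\,t<\tau\big]+e^{-\varepsilon^{-3/2}}\sup|\varphi|.
$$

Lemma 10 gives

$$
[\mathcal E]\le C\varepsilon^{-\kappa-3},\qquad[1_{\Omega\setminus U_2}]=O(e^{-c/\varepsilon}).\tag{17}
$$

By Lemma 11(2) and the strong Markov property at $\zeta$, we have $\mathbb E_{z'}[|\varphi(Z_{t_0})|;\,t_0<\tau]\le[\varphi]$ for *every* starting point $z'$. Now let $z\in\mathcal C$, and let $\tau'\le\tau$ be a stopping time. Conditioning at time $t-t_0$ for $t\ge t_0$ and integrating in $t$ gives

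$$
\mathbb E_z\int_0^{\tau'}|\varphi(Z_t)|\,dt\le(t_0+\mathbb E_z\tau')\,[\varphi].\tag{18}
$$

## 8. Proof of Theorem 2

Formula (2) was proved in §5. We prove parts 1–4.

**Step 1: $Lu$ is close to $g$.** We claim that

$$
[Lu-g]\le O(\varepsilon^\infty)[u]+O(e^{-(\Delta+c)/\varepsilon}).\tag{19}
$$

By compactness, it is enough to bound the contribution of a neighbourhood of each $y\in\bar\Omega$. There are five cases.

- If $Y(y)<y_1$, then $u$ and $g$ vanish near $y$.
- If $y\in\mathcal I\cup S$ and $Y(y)\ge y_1$, then $\chi_1=1$ and $\chi_2=0$ near $y$. So $Lu-g=\theta Lq=O(\varepsilon^\infty)u$.
- If $y\in\mathcal O\setminus S$, then $g=0$ and $u=1+\chi_1(q-1)$ near $y$. By the choice of $\chi_1$, $Lu=O(e^{-c/\varepsilon})$ there. Also $\underline V(y)\ge\Delta$.
- If $y\notin\mathcal B\cup\mathcal O$, then $Lu-g=O(\varepsilon^{-C})$ and $\underline V(y)>\Delta$.
- If $y\in\mathcal B\setminus(\mathcal I\cup\{a\})$, then $\chi_2=0$ near $y$. If $y\notin\operatorname{supp}\chi_1$, everything vanishes near $y$. Otherwise $\ell(y)<0$, so $Lu-g=O(\varepsilon^{-C}e^{-W/\varepsilon})$ near $y$, and $\underline V(y)+W(y)>\Delta$.

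In the last three cases, the inequalities for $\underline V$ come from Lemma 6, and Lemma 11(1) gives the required bound. This proves (19).

Since $\Delta-W\le V$, we have $|g|\le Ce^{-\Delta/\varepsilon}\mathcal E$. Since $u\ge0$ and $u=0$ on the core, Dynkin's formula gives $[u]\le t_0[Lu]+Ce^{-\varepsilon^{-3/2}}$. Combining this with (17) and (19), we obtain

$$
[u]\le\varepsilon^{-C}e^{-\Delta/\varepsilon},\qquad[Lu-g]=O(\varepsilon^\infty)e^{-\Delta/\varepsilon}.\tag{20}
$$

**Step 2: a global test function.** Apply Proposition 9 to $e^{\Delta/\varepsilon}g$, with phase $\psi=\Delta-W$. Let $f$ be the resulting function, and put

$$
\Psi=u-e^{-\Delta/\varepsilon}f.
$$

Fix $N$, and take the order in Proposition 9 sufficiently large. By (14), (17) and (20),

$$
[L\Psi-k_\varepsilon]\le\varepsilon^Nk_\varepsilon,\qquad[\Psi]=O(e^{-c/\varepsilon}).\tag{21}
$$

Since $\Delta\ge3\delta_0$, the function $e^{-\Delta/\varepsilon}f$ is uniformly exponentially small. So $\Psi$ is bounded uniformly in $\varepsilon$, and is exponentially small on the core. It equals $1$ near $\mathcal O\cap\partial\Omega$ and equals $q$ near $S$.

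Let $z\in\mathcal C$. For a bounded stopping time $\tau'\le\tau$, Dynkin's formula with (18) and (21) gives

$$
\mathbb E_z\Psi(Z_{\tau'})=k_\varepsilon\,\mathbb E_z\tau'\,\big(1+O(\varepsilon^N)\big)+O(e^{-c/\varepsilon}).\tag{22}
$$

Taking $\tau'=\tau\wedge t$ and letting $t\to\infty$ shows that $\mathbb E_z\tau\le C/k_\varepsilon\le Ce^{\Delta/\varepsilon}$. Hence (22) holds for every stopping time $\tau'\le\tau$.

**Step 3: the exit point.** Let $\mathcal K\subset\bar\Omega$ be compact, with $\underline V>\Delta$ on $\mathcal K$. By Lemma 11(1), some neighbourhood of $\mathcal K$ is visited from the core before time $\tau\wedge2t_0$ with probability $O(e^{-(\Delta+c)/\varepsilon})$. By Lemma 11(2), the same bound holds from any starting point for visits during $[t_0,2t_0)$ and before $\tau$.

Sum over consecutive blocks of length $t_0$, using the Markov property. The probability of any visit before $\tau$ is at most

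$$
C(1+\mathbb E_z\tau)\,e^{-(\Delta+c)/\varepsilon}=O(e^{-c/\varepsilon}).
$$

By Lemma 6, we may take for $\mathcal K$ the set $\partial\Omega$ minus a neighbourhood of $\mathcal O$. Since jumps are $O(\varepsilon)$, this proves part 3. It also gives $\mathbb E_z\Psi(Z_\tau)=1+O(e^{-c/\varepsilon})$, so (22) proves part 1.

We may equally take for $\mathcal K$ the set $\partial\mathcal B$ minus a neighbourhood of $S$, because $\partial\mathcal B\cap\mathcal O=S$. Thus, except with exponentially small probability, $X_{\tau_{\mathcal B}}$ is near $S$ and $\ell(X_{\tau_{\mathcal B}})=O(\varepsilon)$. At such points $\Psi=\frac12+O(\sqrt\varepsilon)$. So (22) proves part 4.

**Step 4: the exponential law.** For $\vartheta>0$,

$$
\mathbb E_z\big[e^{-\vartheta k_\varepsilon\tau}\Psi(Z_\tau)\big]-\Psi(z)=\mathbb E_z\int_0^\tau e^{-\vartheta k_\varepsilon t}(L\Psi-\vartheta k_\varepsilon\Psi)(Z_t)\,dt.
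$$

By (18), (21) and Step 3, this becomes

$$
\mathbb E_ze^{-\vartheta k_\varepsilon\tau}=\frac{1-\mathbb E_ze^{-\vartheta k_\varepsilon\tau}}\vartheta+o(1).
$$

Hence $\mathbb E_ze^{-\vartheta k_\varepsilon\tau}\to(1+\vartheta)^{-1}$, which is part 2.

All these estimates are uniform over the core. By Lemma 10, Lemma 11(2) and the strong Markov property at $\zeta$, they extend to compact subsets of $\mathcal B\times\Gamma$. ∎

## 9. Proof of Corollary 3

The flow of $\bar v$ preserves $V+W$, so the rank of $\nabla^2(V+W)$ is constant along each instanton. The kernel of this Hessian contains $v$.

**(a)** On a section, the minima of $V+W$ are nondegenerate and form a compact set, so there are finitely many. Laplace's method in the directions transverse to the instantons, applied to (13), gives the complete expansion. To compute $C_0$, apply (2) to a section made of small discs orthogonal to the instantons at the points $x_\gamma$.

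**(b)** Write $n=n_s$, $J=b'(s)$ and $D=D(s)$. Passing to the limit in (10) gives $J^TP_*+P_*J+P_*DP_*=0$, that is,

$$
P_*^{-1}J^T+JP_*^{-1}+D=0.
$$

Put $\xi=P_*^{-1}n$. Multiplying by $n$ on both sides gives $n\cdot\xi=-1$.

Along $\gamma$, the Hessian $\nabla^2(V+W)$ tends to $P_*+nn^T$, whose kernel is exactly $\mathbb R\xi$. So $\gamma$ is nondegenerate, and the direction of $\dot\gamma$ tends to that of $\pm\xi$.

We have $\det(P_*+t\,nn^T)=(1-t)\det P_*$. Differentiating at $t=1$ yields

$$
\det{}'(P_*+nn^T)=|\det P_*|\,|\xi|^2.
$$

Along $\gamma$ we also have $G|\ell|\to1$ and $\nabla\ell\cdot\dot\gamma/\ell\to-\lambda_s$. Hence $G|\dot\gamma|\to\lambda_s|\xi|$. Letting $x_\gamma\to s$ in (3), we find that $K(\gamma(t))$ converges and

$$
C_0=\frac{\lambda_s}{2\pi\sqrt{|\det P_*|}}\lim_{t\to\infty}K(\gamma(t)).
$$

Substituting the definition of $K$ gives the stated formula.

**(c)** The bounds are (14). If the coefficients are analytic, so are $H$ and $\mathcal M_\pm$, and hence so are $V$ and $W$ near $\mathcal I$. Let $d=2$, and consider $V+W-\Delta$ on a small ellipse $\{Y=y\}$. It is analytic near its compact zero set. So it either vanishes on the whole ellipse or has finitely many zeros, each of even order. Let $2j$ be the largest order, with $j=\infty$ in the first case. Laplace's method in (2) gives the claim. ∎
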